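# Delooping the 3-sphere, and every compact Lie group, in homotopy type theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct, in the type theory of the HoTT Book, a pointed connected type $B$ and an equivalence $S^3\simeq\Omega B$. The proof uses no choice, excluded middle, Whitehead principle or semisimplicial types. It yields the quaternionic projective spaces $\mathbb{HP}^n$ uniformly in $n$. We then prove a metatheorem: every compact Lie group has a classifying type in the same theory.

## 1. Introduction

A *delooping* of a pointed type $X$ is a pointed connected type $B$ with $X\simeq\Omega B$. Classically, $S^3=SU(2)$ is delooped by $\mathbb{HP}^\infty$. The usual constructions need either a point-set model or the infinitely many coherences of a bar construction. Neither is known to be available in Book HoTT [HoTT].

"Define the/a delooping of $S^3$" is a long-standing entry on the HoTT wiki's list of open problems [Wi]. Mimram and Oleon [MO] describe it in 2025 as an important open problem.

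**Previous results.**

- Licata and Finster [LF] constructed Eilenberg–Mac Lane spaces, which deloop discrete groups and tori.
- Buchholtz and Rijke constructed the real projective spaces [BR1]. They also constructed an H-space structure on $S^3$ and the fibration $S^7\to S^4$ [BR2], whose cofibre is $\mathbb{HP}^2$.
- Mimram and Oleon [MO] constructed the action of the quaternion group $Q$ of order 8 on $S^3$, and its quotient.

To my knowledge, no compact Lie group with nonabelian identity component had been delooped in Book HoTT.

**New results.**

**Theorem A** (in HoTT). *There are an explicit pointed connected type $B$ and an explicit pointed equivalence $S^3\simeq\Omega B$. The type $B$ is the sequential colimit of a self-map of a pushout*
$$\|\mathbb{RP}^2\|_2\longleftarrow K(Q,1)\longrightarrow\|\mathbb{RP}^2\|_2 .$$

**Corollary B** (in HoTT). *There are types $\mathbb{HP}^n$ and maps $S^{4n+3}\to\mathbb{HP}^n$, indexed by $n:\mathbb N$, with fibre $S^3$ and cofibre $\mathbb{HP}^{n+1}$. Moreover $\mathbb{HP}^0\simeq1$ and $\operatorname{colim}_n\mathbb{HP}^n\simeq B$.*

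For a finite CW complex $X$, let $\underline X$ be the closed type built by the same cell attachments (see §5.1).

**Theorem C** (metatheorem). *Let $G$ be any compact Lie group.*

1. *There is a closed pointed type $B_G$ such that HoTT proves that $B_G$ is connected and $\Omega B_G\simeq\underline G$.*
2. *For each finite $G$-CW complex $X$ there is a closed map $X/\!/G\to B_G$ with fibre $\underline X$.*
3. *In a model of the theory in a Grothendieck ∞-topos, $B_G$ and $X/\!/G$ are the constant objects on the classical $BG$ and the Borel construction $X_{hG}$.*

Theorem C gives $BO(n)$, $BU(n)$, $BSp(n)$ and their tautological sphere bundles for each external $n$. It does not give an internal function $n\mapsto BU(n)$. The proofs here have not been machine-checked.

**Method.** The starting point is the idea behind Christensen and Scoccola's proof of the Hurewicz theorem [CS]. Pointed maps from a sufficiently connected type to a sufficiently truncated one are just group homomorphisms, so they carry no higher coherence data. We use this to write down all our diagrams, and to do obstruction theory in families.

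We then glue classifying types of subgroups, which are 2-types, until the total space of the associated bundle is contractible. The gluing pattern for Theorem A imitates Floyd's $SO(3)$-equivariant map $S^4\to S^4$ of degree zero, used by Conner and Montgomery [CM]. Theorem C uses Oliver's fixed-point-free actions on discs [Ol]. The mod $p$ decompositions of $BG$ in [DMW, JMO] are classical relatives of both constructions.

## 2. Preliminaries

Sections 2–4 are internal to HoTT, except for Remark 4.6. We follow the conventions of [HoTT]. In particular, a map is $n$-connected when its fibres are. We write $H^n(X)=\|X\to K(\mathbb Z,n)\|_0$.

From [HoTT] we use flattening, van Kampen, the long exact sequence, Whitehead's theorem for truncated types, the Hopf fibration, and $\pi_n(S^n)=\mathbb Z$. From [Br] we use the $3\times3$ lemma for pushouts, the Mayer–Vietoris sequence, and the Hopf invariant $\pi_3(S^2)\cong\mathbb Z$.

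**Rigidity** ([CS, Prop. 2.23], extending [BDR, Thm. 5.1]). *Let $n\ge1$. If $X$ is pointed and $(n-1)$-connected and $Z$ is a pointed $n$-type, then*
$$\pi_n:(X\to_*Z)\to\operatorname{Hom}(\pi_nX,\pi_nZ)$$
*is an equivalence.*

Thus a map between pointed connected 1-types is specified by a homomorphism. A square that commutes on $\pi_1$ has a unique pointed filler, and any two parallel pointed homotopies are equal.

**Lemma 2.1.** *If $f:X\to Z$ has 1-truncated fibres, then the square formed by $f$, $\|f\|_2$ and the truncation maps is a pullback.*

*Proof.* The universe of 1-types is a 2-type, so the family of fibres of $f$ extends over $\|Z\|_2$. Let $X'$ be the total space of the extension. It is a 2-type. The map $X\to X'$ is a pullback of $Z\to\|Z\|_2$, so it is 2-connected. Hence it is the 2-truncation of $X$. ∎

Write $\dim X\le d$ if, for every $n\ge d-1$, every family of $n$-connected types over $X$ has an $(n-d)$-connected type of sections. This implies $H^k(X)=0$ for $k>d$. Finite sets have dimension $\le0$.

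**Lemma 2.2.** *If $\dim X,\dim X'\le d$ and $\dim Z\le d-1$, then any pushout $X\sqcup_ZX'$ has dimension $\le d$. In particular $\dim S^d\le d$.*

*Proof.* The type of sections over the pushout is a pullback of two $(n-d)$-connected types over an $(n-d+1)$-connected type. Such a pullback is $(n-d)$-connected. ∎

**Lemma 2.3.** *If the fibres of $X'\to X$ are $m$-element sets, then the kernel of $H^3(X)\to H^3(X')$ is killed by $m$.*

*Proof.* For an $m$-element set $I$, rigidity turns summation $\mathbb Z^I\to\mathbb Z$ into a canonical pointed map $\sigma_I:K(\mathbb Z,3)^I\to K(\mathbb Z,3)$. It also identifies the composite of the diagonal and $\sigma_I$ with multiplication by $m$.

Suppose $f:X\to K(\mathbb Z,3)$ is null on $X'$. Then for each $x$, the constant function with value $f(x)$ on the fibre $I_x$ equals zero. Applying $\sigma_{I_x}$ gives $mf(x)=0$. ∎

Let $\mathcal O$ be the type of *oriented 3-spheres*: types $S$ merely equivalent to $S^3$, equipped with a generator of $H^3(S)$. Maps between these have a degree, and maps of degree one are equivalences. By univalence, paths in $\mathcal O$ are exactly the maps of degree one.

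Let $X$ be pointed and connected, and let $\zeta:X\to\mathcal O$ have total space $E$. By rigidity and the suspension isomorphism, the orientations give a Thom class, that is, a family of generators $\Sigma\zeta(x)\to_*K(\mathbb Z,4)$. The Gysin sequence [Br; LM, §4.4] then gives an exact sequence
$$\mathbb Z\xrightarrow{\,1\mapsto e(\zeta)\,}H^4(X)\to H^4(E)\to H^1(X).\tag{G}$$
The Euler class $e(\zeta)$ is obtained by evaluating the Thom class at the other pole, so it is natural under pullback. Also, $H^3(X)\to H^3(E)$ is injective, because $E\to X$ is 2-connected and the identity types of $K(\mathbb Z,3)$ are 2-types.

## 3. Construction of $B$

### 3.1 Three finite complexes

We use four pointed connected 1-types:

- the circle $S^1$, with generator $a$;
- the wedge $W=S^1\vee S^1$, with free generators $i,j$;
- the torus $T=S^1\times S^1$, with generators $x,y$;
- the Klein bottle $L$, with $\pi_1L=\langle i,j\mid ijij^{-1}\rangle$.

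Here $L$ is the circle bundle over $S^1$ whose monodromy is inversion. Equivalently, it is $W$ with a 2-cell attached along $ijij^{-1}$.

Define $K$, $F$ and $R$ as the pushouts of the rows of this diagram:
$$\begin{array}{cccccc}
K:\quad&W&\xleftarrow{\ \mu\ }&W&\longrightarrow&1\\
&\downarrow&&\downarrow&&\downarrow\\
F:\quad&L&\xleftarrow{\ \nu\ }&T&\xrightarrow{\mathrm{pr}_2}&S^1\\
&\downarrow&&\downarrow&&\downarrow\\
R:\quad&S^1&\xleftarrow{\ 2\ }&S^1&\longrightarrow&1
\end{array}$$
The horizontal maps are given by
$$\mu(i)=ijij^{-1},\quad\mu(j)=jiji^{-1},\qquad\nu(x)=jiji^{-1}=j^2i^{-2},\quad\nu(y)=i.$$
The element $j^2$ is central in $\pi_1L$, so $\nu$ is well defined.

The upper vertical maps are the inclusion $W\to L$, the map $(i\mapsto1,\ j\mapsto x)$, and the base point. The lower ones are $(i\mapsto1,\ j\mapsto a)$, $\mathrm{pr}_1$, and the trivial map. All four squares commute on $\pi_1$, so rigidity gives pointed maps
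$$K\xrightarrow{\,k\,}F\xrightarrow{\,p\,}R.$$

The type $R$ is $\mathbb{RP}^2$, with universal cover $S^2$ [BR1]. By Lemma 2.2, $K$ and $R$ have dimension $\le2$. By van Kampen, $k$ identifies $\pi_1K$ and $\pi_1F$ with the quaternion group
$$Q=\langle i,j\mid iji=j,\ jij=i\rangle.$$

**Lemma 3.1.** *The fibres of $p$ are circles, and $\pi_2F=0$.*

*Proof.* The three lower vertical maps are surjective on $\pi_1$. Their kernels are infinite cyclic, generated by $i$, $y$ and $a$ respectively. So their fibres are circles, and $\nu$ and $\mathrm{pr}_2$ induce equivalences between these fibres. Both lower squares are therefore pullbacks, and flattening shows that $p$ has circle fibres.

Consider the exact sequence
$$0\to\pi_2F\to\pi_2R=\mathbb Z\xrightarrow{\ \partial\ }\pi_1S^1=\mathbb Z\to Q.$$
The last map sends the generator to $i$, which has order 4. So $\partial=\pm4$ is injective. ∎

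**Lemma 3.2.** *The map $k$ attaches a single 3-cell. Hence $\dim F\le3$ and $F/K\simeq S^3$.*

*Proof.* Attaching the cell $\mu(i)$ first shows that $K$ is the cofibre of $S^1\xrightarrow{x}T\xrightarrow{\nu}L$. So $k$ is a pushout of the map $T/S^1\to S^1$ induced by $\mathrm{pr}_2$, where we collapse the circle $x$.

The torus is a wedge of two circles with a 2-cell attached along the commutator. The commutator becomes null when $x$ is collapsed, so $T/S^1\simeq S^1\vee S^2$. By rigidity, the map to $S^1$ is the collapse of $S^2$, which attaches a 3-cell. ∎

The involution $w$ of $W$ exchanging $i$ and $j$ commutes with $\mu$. It therefore induces $w_K:K\to K$.

**Lemma 3.3.** *The pushout $P_0$ of $R\xleftarrow{pk}K\xrightarrow{pkw_K}R$ is contractible.*

*Proof.* Let $\epsilon:W\to S^1$ be $(i\mapsto1,\ j\mapsto a)$. The two maps $K\to R$ come from the maps of spans $(\epsilon,\epsilon,1)$ and $(\epsilon w,\epsilon w,1)$.

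Since $\epsilon$ collapses the circle $i$, the pushout of $S^1\xleftarrow{\epsilon}W\xrightarrow{\epsilon w}S^1$ is the cofibre of $\epsilon w\circ i=\mathrm{id}_{S^1}$. This is contractible. By the $3\times3$ lemma, $P_0$ is a pushout of contractible types. ∎

### 3.2 The telescope

Put
$$N=\|R\|_2,\qquad A=\|F\|_2,\qquad u=\|p\|_2:A\to N.$$
By Lemma 3.1, $A$ is a $K(Q,1)$. By rigidity we may identify automorphisms of $Q$ with pointed self-equivalences of $A$. We use two of them:
$$w:\ i\leftrightarrow j,\qquad\qquad\tau:\ i\mapsto i,\ j\mapsto ij.$$
The composite $w\tau$ sends $i\mapsto j\mapsto ji\mapsto i$. Hence
$$w^2=1,\qquad(w\tau)^3=1.\tag{1}$$

The formula for $\tau$ also defines an automorphism of $L$. It fixes $i$ and $j^2$, and it lies over the identity of $S^1$. Together with the identities of $T$ and $S^1$, it gives an automorphism of the middle row of the diagram over the bottom row. Taking pushouts and truncating yields a specified homotopy
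$$u\tau\sim u.\tag{2}$$

Set $v=uw$ and $\beta=\tau^{-1}w=w\tau w\tau$. From (1) and (2) we obtain specified homotopies
$$h_1:u\sim u\tau,\qquad h_2:v\tau\sim v\beta,\qquad h_3:u\beta\sim v.$$
For $h_2$, note that $v\beta=u\tau w\tau\sim uw\tau$. For $h_3$, note that $u\tau^{-1}w\sim uw$.

Let $Y$ be the pushout of $N\xleftarrow{u}A\xrightarrow{v}N$. Write $l,r:N\to Y$ for its point constructors and $\mathrm{gl}(z):l(uz)=r(vz)$ for its path constructor.

Define $g:Y\to Y$ by $gl=l$ and $gr=l$, sending $\mathrm{gl}(z)$ to the composite path
$$l(uz)\overset{h_1}{=}l(u\tau z)\overset{\mathrm{gl}(\tau z)}{=}r(v\tau z)\overset{h_2}{=}r(v\beta z)\overset{\mathrm{gl}(\beta z)^{-1}}{=}l(u\beta z)\overset{h_3}{=}l(vz).$$

**Definition.** $B=\operatorname{colim}\,(Y\xrightarrow{g}Y\xrightarrow{g}Y\to\cdots)$.

This type is connected. Let $\iota:N\to B$ be $l$ followed by the inclusion of the first copy of $Y$. Point $B$ at $b_0=\iota(n_0)$, where $n_0$ is the base point of $N$.

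### 3.3 The comparison map

Let $\xi(n)=\sum_{z:R}(|z|=n)$ be the fibre of $R\to N$ over $n$. The composite of the Hopf map and the covering $S^2\to R$ has 1-truncated fibres, and $\|S^3\|_2$ is contractible. Lemma 2.1 therefore gives a pointed equivalence $S^3\simeq\xi(n_0)$.

By rigidity, the map $|k|:K\to A$ satisfies $|k|\,w_K\sim w\,|k|$. So we have a map from the span defining $P_0$ to the span defining $Y$. Hence $R\to N\xrightarrow{\iota}B$ factors through the contractible type $P_0$. This gives a specified pointed null-homotopy
$$H:\prod_{z:R}\,(b_0=\iota|z|).$$
Define
$$\varepsilon:S^3\simeq\xi(n_0)\to\Omega B,\qquad\varepsilon(z,\omega)=H(z)\cdot\mathrm{ap}_\iota(\omega).$$

## 4. Proof of Theorem A

We prove that $\varepsilon$ is an equivalence. This is a proposition, so we may now choose data that merely exist. The plan is to extend $\xi$ to a family over $B$ with contractible total space.

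**Lemma 4.1.** *The family $\xi$ lifts to a map $N\to\mathcal O$.*

*Proof.* Let $\lambda(n)$ be the fibre of $R\to\|R\|_1$ over the image of $n$. There is a fibrewise map $\xi(n)\to\lambda(n)$. At $n_0$ it is a map $\eta:S^3\to S^2$ inducing an isomorphism on $\pi_3$, so it has Hopf invariant $\pm1$.

Transport around a loop in $N$ gives self-equivalences $t$ of $S^3$ and $t'$ of $S^2$ with $\eta t\sim t'\eta$. Taking Hopf invariants gives $\deg t=(\deg t')^2=1$. So the family of two-element sets of orientations has trivial monodromy, and hence has a section. ∎

Fix such a lift, and put $\zeta=\xi u:A\to\mathcal O$. By Lemmas 2.1 and 3.1, the total space of $\zeta$ is $F$, and its projection to $A$ is the truncation map. The fibre $S$ over the base point is thus the 8-sheeted universal cover of $F$. Let
$$\rho:H^3(F)\to H^3(S)=\mathbb Z$$
be restriction, and let $I\subseteq\mathbb Z$ be its image.

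For $\zeta':A\to\mathcal O$, put $M(\zeta')=\prod_{z:A}(\zeta(z)\to\zeta'(z))$. Since $A$ is connected, each element of $M(\zeta')$ has a well-defined fibrewise degree.

**Lemma 4.2.** *The degrees of the elements of $M(\zeta')$ form a coset of $I$. If $\rho$ is injective, then elements of equal degree are merely equal.*

*Proof.* The type $M(\zeta')$ is the type of sections of the pullback of $\zeta'$ to $F$. Since $\dim F\le3$ and the fibres are 2-connected, a section $s_0$ merely exists.

Let $(S',o)$ be an oriented sphere and let $y:S'$. By rigidity there is a unique pointed map $d(y,-):(S',y)\to_*K(\mathbb Z,3)$ representing $o$. Uniqueness means that $d$ is defined for all $(S',o,y)$ at once. The map $d(y,-)$ is a 3-truncation, so it is 3-connected.

Consider the map
$$M(\zeta')\to(F\to K(\mathbb Z,3)),\qquad s\mapsto d(s_0,s).$$
Its fibres are types of sections of 3-connected families over $F$, so they are connected. It therefore induces a bijection $\|M(\zeta')\|_0\cong H^3(F)$.

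On a single sphere, choose a representative $\bar o$ of $o$. Uniqueness gives $d(y,y')=\bar o(y')-\bar o(y)$. Hence
$$\rho[d(s_0,s)]=\deg s-\deg s_0,$$
and both claims follow. ∎

**Lemma 4.3.** *There merely exists a homotopy $\theta:\xi u\sim\xi v$ of maps $A\to\mathcal O$.*

*Proof.* For $\varphi\in\operatorname{Aut}(Q)$, let $D(\varphi)$ be the coset of degrees of $M(\zeta\varphi)$, viewed in the ring $\mathbb Z/I$. Composing fibrewise maps shows that $D(\varphi\psi)=D(\varphi)D(\psi)$ and $D(1)=1$.

By (2), $D(\tau)=1$. Then (1) gives $D(w)^2=1=D(w)^3$, so $D(w)=1$. Thus $M(\zeta w)$ merely contains an element of degree one. Such an element is a homotopy $\zeta\sim\zeta w$. ∎

The triple $(\xi,\xi,\theta)$ defines a family $\Xi:Y\to\mathcal O$. Let $\pi:P\to Y$ be its total space.

**Lemma 4.4.** *The type $P$ is merely equivalent to $S^4$, the map $\rho$ is injective, and $H^3(A)=0$.*

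*Proof.* By flattening, $P$ is the pushout of $R\xleftarrow{p}F\xrightarrow{q}R$ for a map $q$ lying over $v$.

Both $qk$ and $pkw_K$ lift $v|k|:K\to N$ through the 2-connected map $R\to N$. Since $\dim K\le2$, they are merely homotopic. By Lemma 3.3, the pushout of $R\xleftarrow{pk}K\xrightarrow{qk}R$ is contractible. By the $3\times3$ lemma, the cofibre of its map to $P$ is $\Sigma(F/K)\simeq S^4$. Hence $P\simeq S^4$.

Since $H^3(R)=H^4(R)=0$, Mayer–Vietoris gives $H^3(F)\cong H^4(P)\cong\mathbb Z$. The kernel of $\rho$ is killed by 8, by Lemma 2.3, so it is zero.

Finally, $H^3(A)\to H^3(F)\to H^3(S)$ is a composite of injections. It is also zero, because $S\to A$ is constant. ∎

**Lemma 4.5.** *There merely exists a homotopy $\gamma:\Xi\sim\Xi g$. For any such $\gamma$, the induced map $\tilde g:P\to P$ over $g$ is merely homotopic to a constant.*

*Proof.* Since $gl=gr=l$, the family $\Xi g$ is given by a triple $(\xi,\xi,\theta')$ with $\theta':\xi u\sim\xi v$. Both $\theta$ and $\theta'$ are elements of degree one of $M(\zeta w)$. By Lemmas 4.2 and 4.4 they are merely equal. This gives $\gamma$.

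We compute $\tilde g^*$ on $H^4(P)$ using three facts.

- The map $\pi$ is 2-connected, so $Y$ is simply connected. By (G), $\pi^*:H^4(Y)\to H^4(P)$ is surjective and kills $e(\Xi)$.
- Since $H^4(R)=0$, (G) shows that $e(\xi)$ generates $H^4(N)$.
- Since $H^3(A)=0$, Mayer–Vietoris shows that $(l^*,r^*):H^4(Y)\to H^4(N)^2$ is injective.

Let $c\in H^4(Y)$, and write $l^*c=m\,e(\xi)$. Both $g^*c$ and $m\,e(\Xi)$ restrict to $m\,e(\xi)$ along $l$ and along $r$. So they are equal, and
$$\tilde g^*\pi^*c=\pi^*g^*c=m\,\pi^*e(\Xi)=0.$$
Thus $\tilde g$ is a self-map of $S^4$ of degree zero, and is merely null-homotopic. ∎

*Proof of Theorem A.* The pair $(\Xi,\gamma)$ defines a family $\Xi_\infty$ over $B$ with $\Xi_\infty\iota=\xi$. By flattening, its total space is
$$\operatorname{colim}\,(P\xrightarrow{\tilde g}P\xrightarrow{\tilde g}\cdots).$$
Since $\tilde g$ factors through $1$, this colimit is contractible. The same null-homotopy serves at every stage, so no countable choice is involved.

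It follows that there is a family of equivalences $\Xi_\infty(b)\simeq(b_0=b)$. Restricting along $\iota$ gives an element $H'$ of
$$\prod_{n:N}\big(\xi(n)\to(b_0=\iota n)\big)\ \simeq\ \prod_{z:R}(b_0=\iota|z|),$$
whose component at $n_0$ is an equivalence.

Each type $b_0=b$ is merely a 3-sphere, and $\dim R\le2$. So the displayed type is connected, and $H'$ is merely equal to $H$. The component of $H$ at $n_0$ is $\varepsilon$, which is therefore an equivalence. ∎

*Proof of Corollary B.* We apply Rijke's join construction [Ri]. Let $J_n(b)$ be the $(n+1)$-fold join of $b_0=b$, and put $\mathbb{HP}^n=\sum_{b:B}J_n(b)$.

Then $\mathbb{HP}^0$ is contractible and $J_n(b_0)\simeq S^{4n+3}$. The inclusion $J_n(b_0)\to\mathbb{HP}^n$ has fibre $\Omega B\simeq S^3$. Summing the pushouts that define $J_{n+1}(b)=J_n(b)*(b_0=b)$ over $b$ exhibits $\mathbb{HP}^{n+1}$ as the pushout of $\mathbb{HP}^n\leftarrow J_n(b_0)\to1$.

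By [Ri], the colimit is the image of $1\to B$, which is $B$. ∎

**Remark 4.6.** In the model in spaces, $B$ is the standard $BSU(2)$ rather than an exotic delooping.

Let $\mathcal N\subset SU(2)$ be the normalizer of a maximal torus. Then $R=SU(2)/\mathcal N$, so $N=B\mathcal N$ and $\xi$ is the restriction of the universal bundle. By [Re], maps $BQ\to B\mathcal N$ and homotopies between them come from homomorphisms and conjugations. The homomorphisms giving $u$ and $v$ are injective, because the fibres are circles. They are therefore conjugate in $SU(2)$, by an element unique up to sign.

Such an element defines a map $f:Y\to BSU(2)$, and $fg$ is defined by the same element up to sign. The sign can be absorbed by the self-homotopy given by $-1$ on one copy of $N$. So $fg\simeq f$, and we obtain a map $B\to BSU(2)$. Its fibre is the total space shown above to be contractible.

## 5. All compact Lie groups

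We now work in a classical metatheory.

### 5.1 The syntactic ∞-category

Let $\mathcal C$ be the ∞-category obtained from the syntactic category of HoTT by inverting the homotopy equivalences. Its objects and morphisms are represented by closed types and terms. Its equivalences are the provable equivalences.

By [Ka] and [AP, Thms. 6.4 and 6.5], $\mathcal C$ is locally cartesian closed and has finite colimits, and these structures are given by the type formers. Moreover, the universes give univalent morphisms which together classify all morphisms. The universal property of $\|-\|_2$ makes it a reflection onto the 2-truncated objects, and hence an ∞-functor on $\mathcal C$.

Write $\mathrm{Fin}(\mathcal D)$ for the free completion of an ∞-category $\mathcal D$ under finite colimits [Lu, §5.3.6]. The next lemma is the usual descent property.

**Lemma 5.1.** *Suppose that $\Phi:\mathrm{Fin}(\mathcal D)\to\mathrm{Fun}(\Delta^1,\mathcal C)$ preserves finite colimits and sends the morphisms of $\mathcal D$ to pullback squares. Then it sends all morphisms to pullback squares.*

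*Proof.* Let $\mathrm{Cart}\subset\mathrm{Fun}(\Delta^1,\mathcal C)$ be the subcategory whose morphisms are the pullback squares. The target functor $\mathrm{Cart}\to\mathcal C$ is the right fibration classified by $X\mapsto(\mathcal C_{/X})^{\simeq}$.

By univalence, this presheaf is the filtered union of the presheaves represented by the universes. So it takes finite colimits to limits, and therefore $\mathrm{Cart}\to\mathcal C$ creates finite colimits. Colimits in $\mathcal C$ are stable under pullback, so the inclusion of $\mathrm{Cart}$ in $\mathrm{Fun}(\Delta^1,\mathcal C)$ preserves them.

Thus $\Phi|_{\mathcal D}$ has a finite-colimit-preserving extension with values in $\mathrm{Cart}$. By uniqueness, this extension is $\Phi$. ∎

The ∞-category of finite CW homotopy types is $\mathrm{Fin}(*)$. Define $X\mapsto\underline X$ to be the finite-colimit-preserving functor to $\mathcal C$ that sends the point to $1$.

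**Lemma 5.2.** *Let $X\to Z\leftarrow Z'$ be maps of finite spaces, and suppose that the homotopy fibres of $X\to Z$ are finite. Then $X\times_ZZ'$ is finite, and $\underline{(-)}$ preserves this homotopy pullback.*

*Proof.* Finite spaces over $Z$ form $\mathrm{Fin}(Z)$, where $Z$ is viewed as an ∞-groupoid. The functor $X\times_Z-$ preserves finite colimits and sends points to finite spaces, so its values are finite.

Apply Lemma 5.1 to $Z'\mapsto(\underline{X\times_ZZ'}\to\underline{Z'})$. Its hypothesis holds because every morphism of $Z$ is invertible. The morphism $Z'\to Z$ gives the required square. ∎

In particular, $\underline{(-)}$ preserves finite products. It therefore sends a finite disjoint union of tori to a 1-type.

### 5.2 A contractible finite $G$-complex

A *finite $G$-space* is one with the $G$-homotopy type of a finite $G$-CW complex. A compact Lie group is *virtually abelian* if its identity component is a torus. Let $\mathcal A_G$ be the ∞-category of finite $G$-CW complexes with virtually abelian isotropy groups, up to $G$-homotopy equivalence.

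We use two classical theorems.

- **Illman [Il].** A compact smooth $G$-manifold, possibly with boundary, has a finite $G$-CW structure. By induction on cells, restriction to a closed subgroup $J$ therefore preserves finiteness and takes $\mathcal A_G$ to $\mathcal A_J$.
- **Oliver [Ol].** A compact Lie group with nonabelian identity component acts smoothly on some closed disc without fixed points.

The following is a classical statement, and we include its derivation for completeness. A similar resolution of isotropy for finite groups appears in [Wn].

**Proposition 5.3.** *For every compact Lie group $G$ there is an $E\in\mathcal A_G$ whose underlying space is contractible.*

*Proof.* Induct on the dimension of $G$, and then on its number of components. If $G$ is virtually abelian, take a point.

Otherwise, let $D$ be a disc as in Oliver's theorem. By the slice theorem, $D$ has a finite cover by invariant open sets admitting $G$-maps to orbits $G/H_1,\dots,G/H_t$, with each $H_s$ a proper subgroup. Choose a subordinate invariant smooth partition of unity $(f_s)$.

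By Sard's theorem, choose $c_s\in(0,1/t)$ so that, for each nonempty $\sigma\subseteq\{1,\dots,t\}$, the point $(c_s)_{s\in\sigma}$ is a regular value of $(f_s)_{s\in\sigma}$ on both $D$ and $\partial D$. The sets $U_s=\{f_s>c_s\}$ cover $D$. Each intersection $U_\sigma=\bigcap_{s\in\sigma}U_s$ is a compact $G$-manifold with corners, with some faces removed. By collaring and rounding corners, it is a finite $G$-space.

By induction there are contractible $E_s\in\mathcal A_{H_s}$. Let $\tilde U_\sigma$ be the pullback of
$$U_\sigma\longrightarrow\prod_{s\in\sigma}G/H_s\longleftarrow\prod_{s\in\sigma}G\times_{H_s}E_s.$$
These spaces form a diagram over the finite poset of nonempty sets $\sigma$, ordered by reverse inclusion. Put $E=\operatorname{hocolim}_\sigma\tilde U_\sigma$. Each map $\tilde U_\sigma\to U_\sigma$ is a bundle with contractible fibre. So, non-equivariantly,
$$E\simeq\operatorname{hocolim}_\sigma U_\sigma\simeq D.$$

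It remains to show that $\tilde U_\sigma\in\mathcal A_G$. The right-hand map above is a $G$-fibration, so pulling it back commutes with homotopy colimits in the base. We may therefore replace $U_\sigma$ by an orbit $G/J$.

The pullback is then $G\times_J\prod_{s\in\sigma}E_s$, where $J$ acts through an embedding in $\prod_{s\in\sigma}H_s$. The product $\prod E_s$ lies in $\mathcal A_{\prod H_s}$, so its restriction lies in $\mathcal A_J$. Inducing up to $G$ proves the claim. ∎

### 5.3 Proof of Theorem C

Let $\mathcal D$ be the ∞-category of orbits $G/H$ with $H$ virtually abelian. By Elmendorf's theorem [El], $\mathcal A_G=\mathrm{Fin}(\mathcal D)$.

Embed $G$ in $V=SU(n)$ for some $n$. The space $V$ has a finite cell structure with one vertex and no cells of dimension 1 or 2. So $\underline V$ is provably 2-connected. Likewise each $\underline{V/H}$ is provably connected.

The natural map $X\to V\times_GX$ defines a functor
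$$\Phi:\mathcal D\to\mathrm{Fun}(\Delta^1,\mathcal C),\qquad\Phi(G/H)=\big(\underline{G/H}\to\|\underline{V/H}\|_2\big).$$
It sends a morphism $G/H\to G/H'$ to the outer rectangle of
$$\begin{array}{ccccc}
\underline{G/H}&\to&\underline{V/H}&\to&\|\underline{V/H}\|_2\\
\downarrow&&\downarrow&&\downarrow\\
\underline{G/H'}&\to&\underline{V/H'}&\to&\|\underline{V/H'}\|_2
\end{array}$$

The map $V/H\to V/H'$ is a bundle. Its fibre is a homogeneous space of $H'$, hence a finite disjoint union of tori. By Lemma 5.2, the left square is a pullback and the fibre of the middle map over the base point is a 1-type. Since $\underline{V/H'}$ is connected, all fibres of the middle map are 1-types. By Lemma 2.1, the right square is also a pullback.

Extend $\Phi$ to $\mathcal A_G$, preserving finite colimits. By uniqueness of such extensions, it has the form
$$\Phi(X)=(\underline X\to\mathbf b(X)).$$
By Lemma 5.1, it sends every morphism to a pullback square. Each map $\Phi(X)$ is surjective, since this holds for orbits and is preserved by finite colimits.

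Take $E$ from Proposition 5.3, and define
$$B_G=\mathbf b(E),$$
pointed by the map $1\simeq\underline E\to\mathbf b(E)$.

**(1)** This map is surjective, so $B_G$ is connected. A point of $E$ gives a $G$-map $G\to E$, and $\mathbf b(G)=\|\underline V\|_2\simeq1$. Applying $\Phi$ gives a pullback square
$$\begin{array}{ccc}\underline G&\to&1\\\downarrow&&\downarrow\\1&\to&B_G\end{array}$$
The identity element of $G$ identifies the two points of $B_G$ that occur here. Hence $\underline G\simeq\Omega B_G$ in $\mathcal C$, and this equivalence is represented by a closed term.

**(2)** Let $X$ be a finite $G$-CW complex. Then $X\times E\in\mathcal A_G$, by induction on the cells of $E$ and the formula $X\times G/H\cong G\times_HX$. Put $X/\!/G=\mathbf b(X\times E)$. Applying $\Phi$ to the projection $X\times E\to E$ shows that $X/\!/G\to B_G$ has fibre $\underline{X\times E}\simeq\underline X$.

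**(3)** A model in an ∞-topos $\mathcal X$ gives a functor $\mathcal C\to\mathcal X$ preserving $1$, finite colimits and 2-truncation. The constant-object functor $\Gamma^*$ from spaces to $\mathcal X$ also preserves these. So $\mathbf b(G/H)$ is interpreted as $\Gamma^*\|V/H\|_2$, naturally in $G/H$.

The natural map $V/H\to(G/H)_{hG}=BH$ has the 2-connected fibre $V$, and $BH$ is a 2-type. So this map is the 2-truncation of $V/H$.

Thus $\mathbf b(X)$ is interpreted as $\Gamma^*(X_{hG})$, naturally for $X\in\mathcal D$. Both functors preserve finite colimits, so the same holds for all $X\in\mathcal A_G$. Since $E$ is contractible, $E_{hG}\simeq BG$ and $(X\times E)_{hG}\simeq X_{hG}$. ∎

## References

- [AP] D. Apol, M. Petrowitsch, *Elementary ∞-toposes from type theory*, arXiv:2512.18891.
- [BDR] U. Buchholtz, F. van Doorn, E. Rijke, *Higher groups in homotopy type theory*, LICS 2018.
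- [Br] G. Brunerie, *On the homotopy groups of spheres in homotopy type theory*, thesis, arXiv:1606.05916.
- [BR1] U. Buchholtz, E. Rijke, *The real projective spaces in homotopy type theory*, LICS 2017, arXiv:1704.05770.
- [BR2] U. Buchholtz, E. Rijke, *The Cayley–Dickson construction in homotopy type theory*, Higher Structures 2 (2018), arXiv:1610.01134.
- [CM] P. Conner, D. Montgomery, *An example for SO(3)*, Proc. Nat. Acad. Sci. USA 48 (1962), 1918–1922.
- [CS] J. D. Christensen, L. Scoccola, *The Hurewicz theorem in homotopy type theory*, Algebr. Geom. Topol. 23 (2023).
- [DMW] W. Dwyer, H. Miller, C. Wilkerson, *The homotopic uniqueness of BS³*, Lecture Notes in Math. 1298 (1987).
- [El] A. Elmendorf, *Systems of fixed point sets*, Trans. Amer. Math. Soc. 277 (1983).
- [HoTT] The Univalent Foundations Program, *Homotopy Type Theory: Univalent Foundations of Mathematics*, 2013.
- [Il] S. Illman, *The equivariant triangulation theorem for actions of compact Lie groups*, Math. Ann. 262 (1983).
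- [JMO] S. Jackowski, J. McClure, R. Oliver, *Homotopy classification of self-maps of BG via G-actions*, Ann. of Math. 135 (1992).
- [Ka] K. Kapulkin, *Locally cartesian closed quasi-categories from type theory*, J. Topol. 10 (2017).
- [LF] D. Licata, E. Finster, *Eilenberg–MacLane spaces in homotopy type theory*, CSL-LICS 2014.
- [LM] A. Ljungström, A. Mörtberg, *Computational synthetic cohomology theory in homotopy type theory*, arXiv:2401.16336.
- [Lu] J. Lurie, *Higher Topos Theory*, Princeton, 2009.
- [MO] S. Mimram, É. Oleon, *Hypercubical manifolds in homotopy type theory*, arXiv:2506.19402.
- [Ol] R. Oliver, *Smooth compact Lie group actions on disks*, Math. Z. 149 (1976).
- [Re] C. Rezk, *Classifying spaces for 1-truncated compact Lie groups*, Algebr. Geom. Topol. 18 (2018).
- [Ri] E. Rijke, *The join construction*, arXiv:1701.07538.
- [Wi] Homotopy Type Theory wiki, *Synthetic homotopy theory: open problems*, ncatlab.org/homotopytypetheory.
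- [Wn] C. Winges, *On the transfer reducibility of certain Farrell–Hsiang groups*, Algebr. Geom. Topol. 15 (2015).
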